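# Compactness of Einstein manifolds with mean-convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, under a two-sided Ricci bound, the metric and mean curvature of a mean-convex, non-minimal boundary control a collar of definite size. This holds in every dimension, with no assumption on the topology, volume, sectional curvature or injectivity radii of the filling. It follows that Ricci-flat fillings with converging mean-convex boundary data subconverge smoothly up to the boundary, away from an interior set of codimension four. This gives compactness theorems for Calabi–Yau, $G_2$ and $\mathrm{Spin}(7)$ manifolds with boundary. In dimension four it gives orbifold compactness and finiteness of diffeomorphism types, and settles the case of hyperkähler fillings with $(-2)$-classes left open by H. Liu.

## 1. Introduction

Donaldson [D1, D2] and Fine–Lotay–Singer [FLS] proposed to study special holonomy through boundary value problems. This requires a compactness theory whose hypotheses concern only the boundary. A priori, distant parts of the boundary may come together, the volume may collapse, and curvature may concentrate at the boundary. Donaldson [D2, §3] identified mean convexity as the condition that should prevent the first of these.

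### Previous results

- Anderson–Katsuda–Kurylev–Lassas–Taylor [AKKLT] proved compactness under Ricci bounds and a Lipschitz bound on the mean curvature. They assume lower bounds on the interior and boundary injectivity radii of the filling.
- Liu [L1] proved compactness for hyperkähler triples on a fixed 4-manifold with strictly mean-convex boundary. He assumes that there are no homology classes of square $-2$, or that their periods stay away from zero. His thesis [L2] treats Einstein 4-manifolds under further topological conditions. These conditions exclude bubbling. He leaves open whether a uniform collar exists without them [L1, §4.6].
- Under lower curvature bounds, Yamaguchi–Zhang [YZ] and Huang–Yamaguchi [HY] show that manifolds whose inradius tends to zero converge to a quotient of the limiting boundary by an involution. Bruè–Naber–Semola [BNS] treat noncollapsed limits with convex boundary.

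### Results

Throughout, $n\ge3$, $m=n-1$, and $(M^n,g)$ is compact and connected with nonempty boundary $(Y,\gamma)$. Write $\nu$ for the outward normal, $A=\nabla\nu$ for the second fundamental form, and $H=\operatorname{tr}A$. The distance and closed balls of $M$ are $d$ and $B_s$. Those of $Y$ are $d_Y$ and $B^Y_s$, with $d_Y=\infty$ between components.

Let $\mathcal M(\Lambda)$ be the class of such manifolds with
$$|\mathrm{Ric}_M|\le\Lambda^2,\qquad |\mathrm{Ric}_Y|\le\Lambda^2,\qquad \operatorname{inj}(Y,\gamma)\ge\Lambda^{-1},\qquad |H|\le\Lambda .$$
The Gauss equation $|A|^2=H^2-R_Y+R_M-2\mathrm{Ric}(\nu,\nu)$ gives $|A|\le C(n)\Lambda$.

Fix $p=4n$. The *boundary radius* $r(y)$ of $y\in Y$ is the supremum of those $\rho$ for which a neighbourhood of $y$ has coordinates, centred at $y$, onto $B^+_\rho=\{|x|<\rho,\ x^n\ge0\}$ with
$$\|g-\delta\|_{L^\infty}+\rho^{1-n/p}\|\partial g\|_{L^p}\le 1/100 .$$

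The first theorem classifies all degenerations at the boundary. It needs no sign condition on $H$.

**Theorem A.** *Let $M_i\in\mathcal M(\Lambda)$ and $r(y_i)\to0$. Then a subsequence of $(M_i,r(y_i)^{-1}d,y_i)$ converges in the pointed Gromov–Hausdorff sense to a flat slab $\mathbb R^m\times[0,\ell]$ or to a twisted slab*
$$\mathbb R^{m-k}\times\big(\mathbb R^k\times[-\ell/2,\ell/2]\big)/\{\pm1\},\qquad 3\le k\le m,$$
*where $2/3\le\ell\le6$. Moreover, in every $M\in\mathcal M(\Lambda)$,*
$$r(y)\ge c(n)\min\{\Lambda^{-1},\operatorname{cut}(y)\},$$
*where $\operatorname{cut}(y)$ is the time for which the normal geodesic from $y$ minimizes distance to $Y$.*

The main estimate says that mean convexity excludes these degenerations.

**Theorem B.** *Given $n,\Lambda,h,R$, there is $c>0$ with the following property. Let $M\in\mathcal M(\Lambda)$ satisfy $H\ge-c$. Suppose that one of the following holds at $y_0\in Y$:*

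1. *$H\ge h$ on $B^Y_h(y_0)$;*
2. *$r(y_0)\ge h$;*
3. *$\operatorname{vol}B_{1/h}(y_0)\ge h$.*

*Then $r\ge c$ on $Y\cap B_R(y_0)$.*

**Theorem C.** (a) *Let $M_i\in\mathcal M(\Lambda)$ have bounded diameter. Suppose $H_i\ge-o(1)$ everywhere, and $H_i\ge h$ on some boundary ball of fixed radius $h>0$. Then a subsequence converges without collapse to a compact space $X$. Outside a compact interior set $S$ of Hausdorff dimension at most $n-4$, the space $X$ is a manifold with boundary and the metrics converge in a Hölder norm. If $n=4$, then $X$ is an orbifold and the $M_i$ have finitely many diffeomorphism types.*

(b) *Let $M_i$ be Einstein, with bounded Einstein constants $\lambda_i$ and common boundary $Y$. Suppose $(\gamma_i,H_i)\to(\gamma,H)$ smoothly, where $\gamma$ is a metric, $H\ge0$ and $H\not\equiv0$. Assume either that $Y$ is connected and $\lambda_i\ge0$, or that the diameters are bounded. Then (a) applies, and $\int_{M_i}|\mathrm{Rm}|^2$ is bounded. The convergence on $X\setminus S$ is smooth up to the boundary, and the limit is Einstein with boundary data $(\gamma,H)$.*

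For $G=SU(n/2)$, $Sp(n/4)$, $G_2$ or $\mathrm{Spin}(7)$, a torsion-free $G$-structure is given by parallel forms. Its *boundary structure* consists of the pull-backs to $Y$ of these forms and of their contractions with $\nu$. It is a closed framing for hyperkähler 4-manifolds, an $SU(3)$-structure for $G_2$, and a $G_2$-structure for $\mathrm{Spin}(7)$. It determines $\gamma$ algebraically. It determines $A$ through its first derivatives, since a parallel spinor restricts to a solution of $\nabla_v\psi=\pm\frac12A(v)\cdot\psi$ [BGM].

**Corollary D.** *Let $M_i$ carry torsion-free $G$-structures and have common connected boundary $Y$. Suppose that the boundary structures converge smoothly to a structure of the same type with $H\ge0$, $H\not\equiv0$. Then Theorem C(b) applies, and on $X\setminus S$ the $G$-structures subconverge smoothly to a torsion-free $G$-structure with the limiting boundary value.*

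**Corollary E.** *On a closed connected oriented 3-manifold, consider the closed framings with $H\ge0$, $H\not\equiv0$. Those that bound a compact hyperkähler orbifold, with isolated interior singularities, form a relatively closed subset. Any sequence of such fillings whose boundary values converge in this class subconverges to a hyperkähler orbifold filling of the limit.*

For smooth hyperkähler fillings, the bubble argument of [L1, §4.4] shows that $S$ is empty when the periods of $(-2)$-classes stay away from zero. So the compactness statements of [L1, Theorems 1.2, 1.3] are special cases.

### Sharpness and scope

Each condition on $H$ in case 1 of Theorem B is needed.

- The products $T^m\times[0,\varepsilon]$ collapse with $H\equiv0$.
- Without a sign condition, the boundary of a Euclidean domain can come to touch itself [D2, §3.2].
- Without the upper bound, take $\Omega_i\times T^{n-2}$, where $\Omega_i$ are uniformly convex plane domains of fixed perimeter that develop an acute corner.

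Domains in shrinking Eguchi–Hanson spaces, multiplied by tori, show that $\dim S=n-4$ occurs. Twisted slabs occur in the Kummer example of [L1, §4.2].

We do not characterize the fillable boundary values. In the $G_2$ case we use the whole boundary $SU(3)$-structure, whereas the elliptic problem of [D1] prescribes only its 3-form.

### Idea of the proof

Where $r$ is small, $M$ is a thin layer between two sheets of $Y$. By the second variation formula, its width is almost superharmonic. This fails near the core of a twisted slab, where bubbles may sit, and the minimum of the width may lie exactly there.

We show that at every larger scale the cores are close to a plane of codimension at least three in $Y$. A barrier that tends to $-\infty$ along that plane then gives a Harnack inequality for $r$. The layer structure and the Harnack inequality are proved together, by induction on scales.

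## 2. Preliminaries

To *magnify* by $\lambda\ge1$ is to multiply distances by $\lambda$. This takes $\mathcal M(\Lambda)$ to $\mathcal M(\Lambda/\lambda)$. We pass to subsequences without comment.

The definition of $r$ gives directly:

- **(R1)** $r$ is positive and 2-Lipschitz with respect to $d$.
- **(R2)** If $z\in Y$ and $d(y,z)\le r(y)/2$, then $d_Y(y,z)\le2d(y,z)$.
- **(R3)** If $t<r(y)$, then $B_t(y)$ contains a point at distance at least $t/3$ from $Y$.

We use the following known results, all of which are local.

**(F1)** [A] If $M_i\in\mathcal M(\Lambda_i)$ and $\Lambda_i\to0$, then $Y_i$ has coordinates, centred at any given points and exhausting $\mathbb R^m$, in which $\gamma_i\to\delta$ in $C^1_{\rm loc}$.

**(F2)** [A, CC, CN] Consider a limit of relatively compact interior balls with bounded Ricci curvature and volume bounded below. Its balls of radius $s$ have volume at most $Cs^n$. The points with no Euclidean tangent cone form a closed set $S$ of dimension at most $n-4$. Off $S$ the convergence is $C^{1,\alpha}$ for all $\alpha<1$, and smooth in the Einstein case. If $\mathrm{Ric}\to0$, the limit is smooth and Ricci-flat off $S$. Nearby points outside $S$ can be joined outside $S$ by curves of almost minimal length [CC, II, §3].

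**(F3)** In the same setting, $\int|\mathrm{Rm}|^2$ is bounded on smaller balls [CN, JN]. If $n=4$, then $S$ is a discrete set of orbifold points. Along a subsequence, the manifolds are then obtained smoothly from the limit by gluing in fixed finite trees of ALE spaces [AC, Ba, CN]. An Einstein limit metric extends smoothly over the orbifold points [BKN].

### Convergence when $r$ is bounded below

Suppose $M_i\in\mathcal M(\Lambda)$ and, for each $R$,
$$\liminf_i\ \inf_{Y_i\cap B_R(y_i)}r>0.\tag{1}$$
Let $x\in B_R(y_i)$ have nearest boundary point $z$, at distance $t>0$. Then $B_t(x)$ contains a ball of radius $\min\{t,r(z)/4\}$ lying in the chart at $z$. By Bishop–Gromov in $B_t(x)$, the balls about $x$ of radius less than $t$ are uniformly noncollapsed.

We can therefore apply (F2) in the interior, and the usual Cheeger–Gromov construction to the boundary charts, whose transition maps are bounded in $W^{2,p}$. We obtain a proper limit length space $X$ with a closed interior singular set $S$. The set $X\setminus S$ is a connected dense manifold with boundary, and its length metric is the restriction of $d$. Its compact subsets embed in $M_i$, boundary to boundary, so that the pulled-back metrics are bounded in $W^{1,p}$ and converge uniformly. Intrinsic distances between boundary points converge in $[0,\infty]$.

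**Lemma 2.1.** *Let $M_i\in\mathcal M(\Lambda_i)$ with $\Lambda_i\to0$. Suppose that, in $W^{2,p}$ boundary coordinates on $B_1^+$, the metrics $g_i$ are bounded in $W^{1,p}$ and converge uniformly to a metric $g_\infty$.*

(a) *Near $0$, the double of $g_\infty$ is real analytic and Ricci-flat in suitable coordinates.*

(b) *If $g_\infty=\delta$, then $r(0)\ge1/2$ in $M_i$ for large $i$.*

*Proof.* After a linear change, $g_\infty(0)=\delta$. On $B_\rho^+$ solve $\Delta u^a=0$, with $u^a=x^a$ on the hemisphere. On the flat face impose $\partial_\nu u^a=0$ for $a\le m$, and $u^n=0$. In (a) take $\rho$ small. In (b) take $\rho=1$.

In scale-invariant norms, $u-x$ is small in $W^{1,2}$ by the energy estimate, and is locally bounded in $W^{2,p}$ up to the face. So it is small in $C^1$ on $B^+_{3\rho/4}$, and in case (b) it tends to zero there. Thus $u$ is a smooth boundary chart of $M_i$, in which the inverse metric $G^{ab}=\langle du^a,du^b\rangle$ is bounded in $W^{1,p}$.

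Bochner's formula gives
$$\Delta G^{ab}=2\langle\nabla^2u^a,\nabla^2u^b\rangle+2\mathrm{Ric}(\nabla u^a,\nabla u^b).$$
On the face, for $a,b\le m$,
$$G^{an}=0,\qquad \partial_\nu G^{ab}=-2A(\nabla u^a,\nabla u^b),\qquad \partial_\nu G^{nn}=-2HG^{nn}.$$
The second identity comes from differentiating the Neumann conditions tangentially. The third comes from $\Delta u^n=0$.

Reflect $G^{an}$, $a\le m$, oddly and the other components evenly. This gives the metric of the double. It is bounded in $W^{1,p}$, the coordinates are weakly harmonic, and
$$\partial_c\big(\sqrt g\,G^{cd}\partial_dG^{ab}\big)=2\sqrt g\,\langle\nabla^2u^a,\nabla^2u^b\rangle+f^{ab}+\partial_nF^{ab},\tag{2}$$
with $f,F\to0$ in $L^\infty$. Here $f$ is the Ricci term. The term $\partial_nF$ is the measure on the face produced by the Neumann data.

The quadratic term in (2) is bounded in $L^{p/2}$, and $p/2>n$. Interior estimates for divergence-form equations with Hölder coefficients therefore bound $G_i$ locally in every $W^{1,q}$. Let $G_\infty$ be the uniform limit. Testing (2) with a cut-off multiple of $G_i-G_\infty$ gives strong convergence in $W^{1,2}$, and interpolation gives it in $W^{1,p}$. This proves (b).

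In general $G_\infty$ solves (2) with $f=F=0$, so it is analytic. The coordinates are harmonic, so Bochner's formula shows that it is Ricci-flat. ∎

## 3. Blow-up limits

The limits below are flat away from a singular set about which we know only its dimension. The next lemma develops such a space.

**Lemma 3.1.** *Let $Z$ be a proper metric space, and let $S\subset Z$ be closed with $\mathcal H^{n-2}(S)=0$. Suppose that $Z\setminus S$ is connected and locally isometric to $\mathbb R^n$. Suppose also that $\operatorname{vol}B_s(z)\le Cs^n$ for small $s$, locally uniformly in $z\in S$. Then there is a 1-Lipschitz map $\Phi:\mathbb R^n\to Z$ such that, with $U=\Phi^{-1}(Z\setminus S)$:*

- *almost every pair of points of $\mathbb R^n$ spans a segment in $U$;*
- *$\Phi:U\to Z\setminus S$ is a Riemannian covering.*

*Proof.* Let $\mathcal F$ be the orthonormal frame bundle of $Z\setminus S$, with its natural measure $\mu$. For $v\in\mathbb R^2\subset\mathbb R^n$, let $T_vf$ be the parallel translate of the frame $f$ along $t\mapsto\exp(tf(v))$, $0\le t\le1$, when this geodesic exists. On its open domain $T_v$ is injective. It preserves $\mu$, being a translation in flat coordinates.

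Let $\rho(f)$ be the radius of the largest open disc about $0$ on which $T_vf$ is defined. By flatness, the base point of $T_vf$ is a 1-Lipschitz function of $v$ on this disc. If $\rho(f)<\infty$, its extension sends some point of the boundary circle into $S$.

Fix a compact set $\mathcal K\subset\mathcal F$ and $N<\infty$. Cover the part of $S$ within distance $N$ of the base of $\mathcal K$ by small balls $B_{s_j}(z_j)$, with $s_j<\inf_{\mathcal K}\rho$ and $\sum s_j^{n-2}<\varepsilon$. Suppose $f\in\mathcal K$ and $\rho(f)\le N$. Then for some $j$, the set of $|v|<N$ with $T_vf$ based in $B_{2s_j}(z_j)$ has area at least $cs_j^2$. Fubini's theorem gives
$$\mu\{f\in\mathcal K:\rho(f)\le N\}\le\sum_j Cs_j^{-2}N^2s_j^n\le CN^2\varepsilon.$$
Hence $\rho=\infty$ almost everywhere.

So for some $q\in Z\setminus S$, the open domain $U_0\subset\mathbb R^n$ of $\exp_q$ contains almost every 2-plane through the origin. In particular, it contains the segment between almost every pair of points. The map $\exp_q$ is a local isometry on $U_0$. It is therefore 1-Lipschitz, and extends to a map $\Phi$ on $\mathbb R^n$.

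If $\Phi(v)\notin S$, a small open ball $B$ about $v$ maps into a Euclidean chart. The set $U_0\cap B$ is connected and dense in $B$, so $\Phi$ is a rigid motion on $B$. Thus $\Phi$ is a local isometry on all of $U$.

Finally, a partial lift of a curve of finite length in $Z\setminus S$ has a limit in $\mathbb R^n$, and this limit lies in $U$. So such curves lift, and $\Phi|_U$ is a covering. ∎

For four-dimensional hyperkähler orbifold limits, the classification in the next proposition is due to Liu [L1, §4.6].

**Proposition 3.2.** *Let $M_i\in\mathcal M(\Lambda_i)$ with $\Lambda_i\to0$. Suppose that $r(y_i)=1$ and that (1) holds. Then the limit $X$ is a slab or a twisted slab as in Theorem A. For any convergent sequence of boundary points $z_i$,*
$$\ell/6\le\liminf r(z_i)\le\limsup r(z_i)\le3\ell/2.\tag{3}$$

*Proof.* By (F1), each component of $\partial X$ is intrinsically isometric to $\mathbb R^m$. By Lemma 2.1(a), the double $\widehat X$ is analytic and Ricci-flat near $\partial X$. The hypersurface $\partial X$ is fixed by a reflection, so it is totally geodesic.

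In Fermi coordinates, the Einstein equations are a Cauchy–Kovalevskaya system with flat initial metric and zero initial velocity. By uniqueness, $\widehat X$ is flat near $\partial X$. (This argument is from [Ko] and [L1].) The regular part of $\widehat X$ is connected and analytic, so it is flat everywhere.

Apply Lemma 3.1 to $\widehat X$. The set $\Phi^{-1}(\partial X)$ is a nonempty, closed, embedded, totally geodesic hypersurface of $\mathbb R^n$. It is therefore a locally finite union of parallel hyperplanes. The complementary regions map alternately into the two copies of $X$.

Let $\Omega$ be the closure of a region that maps into $X$. It is a half-space or a slab. The set $\Omega\cap U$ is connected and covers $X\setminus S$. Each face of $\Omega$ covers a component of $\partial X$, and so maps bijectively onto it. Hence the covering has degree one or two.

In degree two, the deck transformation is a local isometry of the connected set $\Omega\cap U$, so it is a rigid motion. It exchanges the two faces of $\Omega=\mathbb R^m\times[0,\ell]$. Thus it has the form
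$$\iota(x,t)=(\tau x,\ell-t),$$
where $\tau$ is an isometric involution of $\mathbb R^m$.

Distances in $X\setminus S$ are approximated by curves in $X\setminus S$, and these curves lift. Consequently $X$ is isometric to $\Omega$ in degree one, and to $\Omega/\iota$ in degree two. In the second case, $\operatorname{Fix}\iota$ is a nonempty affine subspace, of dimension $m-k$ say. It maps into $S$, because deck transformations act freely. So $m-k\le n-4$, that is, $k\ge3$.

If $X$ were a half-space, Lemma 2.1(b) at large scales would give $r(y_i)\to\infty$. So $\ell<\infty$. Every boundary point of $X$ is the centre of a regular Euclidean half-ball of radius $\ell/3$, and every point is within $\ell/2$ of $\partial X$. Lemma 2.1(b) and (R3) now give (3). Taking $z_i=y_i$ gives $2/3\le\ell\le6$. ∎

### Thin points

We record the features of these models that we need. For any $M$ and $y\in Y$, put
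$$D(y)=\max\{d_Y(y,z):z\in Y,\ d(y,z)\le7r(y)\}\in[0,\infty].$$
This function is upper semicontinuous. Choose a point $\sigma y$ attaining the maximum, and keep this choice under rescaling. One should think of $\sigma y$ as the point opposite $y$ across the layer. Put
$$Q(y,s)=\frac{m+2}{s^2\operatorname{vol}B^Y_s(y)}\int_{B^Y_s(y)}D^2 .$$
This quantity detects codimension. If $D=2\operatorname{dist}(\cdot,\Pi)$ on $\mathbb R^m$, with $\Pi$ an affine subspace of codimension $k$, then
$$Q(y,s)=4k+4(m+2)s^{-2}\operatorname{dist}(y,\Pi)^2.\tag{4}$$

Set $K=300$. From now on $L\ge10^6$.

**Definition.** A point $y\in Y$, with $r=r(y)$, is *$L$-thin* if the following hold for all $z\in Y\cap B_{Lr}(y)$.

- **(T1)** $r/10\le r(z)\le10r$, and every point of $B_{Lr}(y)$ is within $4r$ of $Y$.
- **(T2)** $\min\{d_Y(z,y),d_Y(z,\sigma y)\}\le d(y,z)+Kr$.
- **(T3)** $d_Y(\sigma\sigma y,y)\le Kr$, and $d_Y(\sigma y,\sigma z)\le d_Y(y,z)+Kr$.
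- **(T4)** $Q(y,s)\ge11$ for $r\le s\le Lr$.

This notion is scale invariant, and it becomes stronger as $L$ increases.

**Corollary 3.3.** *In Proposition 3.2, for each $L$, the point $y_i$ is $L$-thin for large $i$.*

*Proof.* It suffices to consider convergent subsequences. Property (T1) follows from (3) and $2/3\le\ell\le6$.

Let $d_\partial$ be the intrinsic distance of $\partial X$. In both models, sending a point to the other end of its normal segment defines an isometric involution $\tau$ of $\partial X$, and
$$d(a,b)=\min\Big\{d_\partial(a,b),\ \sqrt{\ell^2+d_\partial(\tau a,b)^2}\Big\}.\tag{5}$$

Suppose $z_i\to z$ and $\sigma z_i\to z'$. We have $d(z,\tau z)\le\ell<7\liminf r(z_i)$, so
$$d_\partial(z,z')=\lim D(z_i)\ge d_\partial(z,\tau z).\tag{6}$$
Also $d(z,z')\le63$. By (5), $z'$ is within intrinsic distance $63$ of $\tau z$ or of $z$. Using (6) in the second case, we always get $d_\partial(z',\tau z)\le126$. This and (5) give (T2) and (T3).

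Finally, (4), (6) and Fatou's lemma give $\liminf Q(y_i,s_i)\ge12$ for any $s_i\in[1,L]$. In the untwisted slab the limit is infinite. This gives (T4). ∎

## 4. A Harnack inequality for the boundary radius

In this section we work under the following inductive hypothesis.

> **(H$_L$)** $M\in\mathcal M(1/L)$, and every $y\in Y$ with $r(y)\le1$ is $L$-thin.

It is preserved by magnification. It implies that
$$r(y)\le1/L\quad\Longrightarrow\quad r\le L^{-1/2}\ \text{ on }B^Y_{\sqrt L}(y).\tag{7}$$
Otherwise, by continuity, some $z$ in this ball has $L^{-1/2}<r(z)\le1$. Then $d(y,z)\le Lr(z)$, and (T1) at $z$ gives $r(z)\le10/L$, a contradiction.

Call $(M_i,y_i)$ a *collapsing sequence* if $M_i$ satisfies (H$_{L_i}$), $L_i\to\infty$, and $r(y_i)\le1/L_i$. We identify bounded parts of $Y_i$ with subsets of $\mathbb R^m$ by (F1). By (7), $r\to0$ locally uniformly.

### The large-scale shape of the core

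**Lemma 4.1.** *Along a subsequence of any collapsing sequence, $D\to2\operatorname{dist}(\cdot,\Pi)$ locally uniformly. Here $\Pi\subset\mathbb R^m$ is an affine subspace of codimension at least three, or $\Pi=\emptyset$ and the limit is $+\infty$.*

*Proof.* **Step 1: convergence.** Join two points $z,z'$ of a bounded set by a minimal geodesic of $Y_i$. Subdivide it so that the step starting at $z_j$ has length $L_ir(z_j)$, except for a shorter last step. Summing (T3) gives
$$d_Y(\sigma z,\sigma z')\le(1+K/L_i)\,d_Y(z,z')+o(1).$$
If $D(y_i)\to\infty$, it follows that $D\to\infty$ locally uniformly.

Otherwise $\sigma$ subconverges locally uniformly to a 1-Lipschitz map $\tau:\mathbb R^m\to\mathbb R^m$. By (T3), $\tau^2=\mathrm{id}$. So $\tau$ is an isometric involution, and $D(x)\to|x-\tau x|=2\operatorname{dist}(x,\Pi)$, where $\Pi=\operatorname{Fix}\tau$.

**Step 2: codimension.** Call $(z,s)$ *bad* if $r(z)\le s\le1$ and $Q(z,s)<10$. We claim that under (H$_L$), with $L$ large, there are no bad pairs.

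Suppose that bad pairs exist along a sequence $L_i\to\infty$. In each manifold the infimum of the bad scales is positive, since $Y_i$ is compact. Choose a bad pair $(z_i,s_i)$ with $s_i$ less than twice this infimum, and magnify so that $s_i=1$. By (T4), $r(z_i)<1/L_i$. So we have a collapsing sequence, and Step 1 applies.

Since $Q(z_i,1)<10$, formula (4) shows that $\Pi$ is nonempty, of codimension $k\le2$. For $x\in\Pi$ we have $r(x)\to0$ and $Q(x,1/2)\to4k\le8$. This is a bad pair at half the scale, contradicting the choice of $s_i$.

Now return to the given sequence. If $x\in\Pi$, the claim gives $4\operatorname{codim}\Pi=\lim Q(x,1)\ge10$. ∎

### The width is a supersolution

For $\kappa>0$ define the lower semicontinuous function
$$w_\kappa(y)=\inf\{d(y,z):z\in Y,\ d_Y(y,z)\ge\kappa\}.$$
The next lemma is a viscosity form of the classical Frankel-type second variation argument; compare [D2, §3.3].

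**Lemma 4.2.** *Let $M\in\mathcal M(\Lambda)$. Suppose that $y$ is $L$-thin, $D(y)\ge3\kappa$ and $2Kr(y)\le\kappa$. Write $w=w_\kappa$. Then*
$$r(y)/2\le w(y)\le7r(y).\tag{8}$$
*Let $\varphi$ be smooth on $B^Y_{2Kr(y)}(y)$, with $|\nabla\varphi|\le1/(8K)$. Suppose that $w-\varphi$ attains its minimum over this ball at $y$. Then, at $y$,*
$$\Delta_Y\varphi+H(y)+\inf_YH\le\Lambda^2w+C(n)|\nabla\varphi|^2\big(|\nabla^2\varphi|+\Lambda\big).\tag{9}$$

*Proof.* Write $r=r(y)$ and $l=w(y)$. The point $\sigma y$ gives the upper bound in (8), and (R2) gives the lower bound.

By (T2), each $x\in Y\cap B_{7r}(y)$ is of one of two kinds.

- *Near:* $d_Y(x,y)<2Kr\le\kappa$. Then $d_Y(x,y)\le4K\,d(x,y)$. This follows from (R2) if $d(x,y)\le r/2$, and is immediate otherwise.
- *Far:* $d_Y(x,\sigma y)<\kappa$. Then $d_Y(x,y)>2\kappa$.

Let $z$ realize $w(y)$. It is far. Let $c:[0,l]\to M$ be a unit-speed shortest path from $y$ to $z$.

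Suppose $x=c(t)\in Y$ for some $0<t<l$. The point $x$ cannot be far, by minimality of $l$. If it is near, then $d_Y(x,z)\ge\kappa$, so $w(x)\le l-t$. But the hypothesis on $\varphi$ gives
$$w(x)\ge l-d_Y(x,y)/(8K)\ge l-t/2 .$$
This is a contradiction. Thus $c$ is a geodesic that meets $Y$ only at its ends.

The function $d(y',z')-\varphi(y')$ on $Y\times Y$ has a local minimum at $(y,z)$. Hence $T=c'$ is normal to $Y$ at $z$. It is transverse to $Y$ at $y$: otherwise moving $y$ along $Y$ in the direction $T$ would decrease $d$ at rate one, whereas $|\nabla\varphi|<1$. So all small variations of $c$ with ends on $Y$ stay in $M$. The first variation gives
$$T(0)=-\nabla\varphi-b\nu,\qquad b=\sqrt{1-|\nabla\varphi|^2}.$$

Take a parallel orthonormal frame $E_1,\dots,E_m$ of $T^\perp$. Choose $a_j$ so that $v_j=E_j(0)+a_jT(0)$ is tangent to $Y$. Use the variation fields $E_j+a_j(1-t/l)T$, with the ends moving along geodesics of $Y$. Summing the second variations gives
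$$\sum_j\nabla^2\varphi(v_j,v_j)\le-\int_0^l\mathrm{Ric}(T,T)\,dt-H(z)-b\sum_jA(v_j,v_j).$$
The $v_j$ are orthonormal for $\gamma-d\varphi\otimes d\varphi$, so
$$\sum_jv_j\otimes v_j=\gamma^{-1}+b^{-2}\nabla\varphi\otimes\nabla\varphi.$$
Since $|A|\le C\Lambda$ and $1-b\le|\nabla\varphi|^2$, inequality (9) follows. ∎

### The growth lemma

It is essential below that $c_1$ does not depend on $\theta$.

**Lemma 4.3.** *There is $c_1=c_1(n)\in(0,1)$ such that, for each $\theta\in(0,1)$, the following holds for all large $L$. Assume (H$_L$) and $r(y)\le1/L$. Suppose that $r\ge a>0$ on $B^Y_{1/10}(z)$ for some $z\in B^Y_1(y)$, and that $H\ge-a/L$ on $Y$. Then*
$$r\ge c_1a\ \text{ on }B^Y_{\theta/10}(z')\quad\text{for some }z'\in B^Y_\theta(y).$$

*Proof.* Put $c_0=\frac12\,40^{-m}(2^{-m}-3^{-m})$ and $c_1=c_0/14$. Suppose there are counterexamples with $L_i\to\infty$. They form a collapsing sequence, so $a_i\to0$. Let $z_i\to z$, and let $\Pi$ be given by Lemma 4.1.

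Choose $z'$ with $|z'|\le\theta/2$ and $\operatorname{dist}(z',\Pi)\ge\theta/2$. Put $\mu=c_0\sqrt\theta/2$ and
$$\psi(x)=40^{-m}\big(|x-z|^{-m}-3^{-m}\big)-\mu\operatorname{dist}(x,\Pi)^{-1/2}.$$
The last term is omitted if $\Pi=\emptyset$. In $\mathbb R^k$ one has $\Delta|x|^{-q}=q(q+2-k)|x|^{-q-2}$. Since $\operatorname{codim}\Pi\ge3$, we get $\Delta\psi>0$ on the compact set
$$\mathcal K=\{1/40\le|x-z|\le4,\ \operatorname{dist}(x,\Pi)\ge\mu^2/2\}.$$
Also $\psi<1$ on $\mathcal K$.

Take $\kappa=\mu^2/4$, $w=w_\kappa$ and $\varphi_i=a_i\psi/2$. For large $i$, the first three hypotheses of Lemma 4.2 hold throughout $\mathcal K$. We claim that $w\ge\varphi_i$ on $\mathcal K$.

Where $|x-z|\le1/20$, this follows from $w\ge r/2\ge a_i/2$. Where $|x-z|\ge3$ or $\operatorname{dist}(x,\Pi)\le\mu^2$, it follows from $\psi\le0$. So a negative minimum of $w-\varphi_i$ would lie at a definite distance from $\partial\mathcal K$. At such a point $w<a_i$, and (9) gives
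$$\tfrac12a_i\Delta_{\gamma_i}\psi\le2a_i/L_i+a_i/L_i^2+Ca_i^2 .$$
Divide by $a_i$ and use $\gamma_i\to\delta$ in $C^1$. This contradicts $\min_{\mathcal K}\Delta\psi>0$, and the claim follows.

Now let $|x-z'|\le\theta/8$. Then $|x-z|\le2$ and $\operatorname{dist}(x,\Pi)\ge\theta/4$. If $|x-z|\le1/20$, then $r(x)\ge a_i$. Otherwise $x\in\mathcal K$ and $\psi(x)\ge c_0$, so
$$r(x)\ge w(x)/7\ge c_1a_i.$$
Thus the conclusion holds for large $i$, a contradiction. ∎

Fix $\theta=c_1^2$, and fix $L_*=L_*(n)\ge\max\{10^6,1/\theta\}$ for which Lemma 4.3 holds.

**Proposition 4.4 (Harnack inequality).** *Assume (H$_{L_*}$), $0<a\le1$ and $H\ge-a/L_*$. If $r\ge a$ on $B^Y_{1/10}(z)$, then*
$$r\ge a^2/(9L_*)\quad\text{on }B^Y_1(z).$$

*Proof.* Given $y\in B_1^Y(z)$, let $j\ge0$ be the least integer with $r(y)>\theta^j/L_*$. We may assume $j\ge1$.

For $l=0,\dots,j-1$, apply Lemma 4.3 after magnifying by $\theta^{-l}$, with $a$ replaced by $(c_1/\theta)^la$. The condition on $H$ persists because $c_1/\theta>1$. We obtain $z_j\in B^Y_{\theta^j}(y)$ with $r(z_j)\ge c_1^ja$ in the original scale. By (R1),
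$$c_1^ja\le r(y)+2\theta^j\le\theta^{j-1}/L_*+2\theta^j\le3\theta^j .$$
Hence $a^2\le9\theta^j<9L_*r(y)$. ∎

**Proposition 4.5.** *Let $M_i$ satisfy (H$_{L_*}$) and $H_i\ge-o(1)$. If $r(y_i)\to0$, then for every $R$,*
$$\sup_{Y_i\cap B_R(y_i)}r\to0\qquad\text{and}\qquad\operatorname{vol}B_R(y_i)\to0 .$$

*Proof.* **Step 1: intrinsic balls.** Suppose that $r(z_i)$ is bounded below and $d_Y(y_i,z_i)$ is bounded. After a fixed magnification, $r\ge1/2$ on $B^Y_{1/10}(z_i)$. Apply Proposition 4.4 repeatedly, each time moving the centre a distance $1/2$ towards $y_i$. After a bounded number of steps we get a lower bound for $r(y_i)$, a contradiction.

The same argument applies at $\sigma y_i$, since $r(\sigma y_i)\le10r(y_i)$. So for each $s$, $r\to0$ uniformly on
$$\mathcal T_i(s)=B^Y_s(y_i)\cup B^Y_s(\sigma y_i).$$

**Step 2: balls in $M_i$.** Let $c$ be a unit-speed curve from $y_i$ of length at most $R$, extended as a constant past its end. Put $t_0=0$. Let $x_j$ be a nearest boundary point to $c(t_j)$, and put $r_j=r(x_j)$ and $t_{j+1}=t_j+r_j$.

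Assume inductively that $r_j\le1/10$ and $d(c(t_j),x_j)\le40r_j$. Then (T1) gives
$$d(x_j,x_{j+1})\le45r_j,\qquad d(c(t_{j+1}),x_{j+1})\le4r_j\le40r_{j+1}.$$
By (T2), $x_{j+1}$ is within intrinsic distance $(45+K)r_j$ of $x_j$ or of $\sigma x_j$. Both of these points are thin. Applying (T3) at them shows that $x_{j+1}$ and $\sigma x_{j+1}$ both lie within intrinsic distance $13Kr_j$ of $\{x_j,\sigma x_j\}$.

Summing, $x_{j+1}\in\mathcal T_i(13Kt_{j+1})$. For large $i$, Step 1 allows the induction to continue until $t_j\ge R$. This takes finitely many steps, since $\min_{Y_i}r>0$.

So every point of $B_R(y_i)$ is within $o(1)$ of a nearest boundary point that lies in $\mathcal T_i(13K(R+1))$. This proves the first assertion. That set has bounded area, so the Heintze–Karcher inequality [HK] gives the second. ∎

## 5. Proofs of Theorems A and B

We now remove the inductive hypothesis.

**Proposition 5.1.** *For every $L\ge L_*$ there is $\varepsilon=\varepsilon(n,L)>0$ such that, in any $M\in\mathcal M(\Lambda)$, every $y\in Y$ with $\Lambda r(y)\le\varepsilon$ is $L$-thin.*

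*Proof.* Otherwise there are $M_i\in\mathcal M(\Lambda_i)$ with points that are not $L$-thin and at which $\Lambda_ir\to0$. Choose a point $y_i$ that is not $L$-thin, with $r(y_i)$ less than twice the infimum of $r$ over all such points. Rescale so that $r(y_i)=2$.

Now $\Lambda_i\to0$, and all points with $r\le1$ are $L$-thin. So (H$_{L_*}$) holds for large $i$, and $H_i\to0$ uniformly. If $r(z_i)\to0$ at bounded distance from $y_i$, Proposition 4.5 centred at $z_i$ would give $r(y_i)\to0$. Hence (1) holds. By Corollary 3.3, $y_i$ is $L$-thin for large $i$, a contradiction. ∎

In particular, for each $L$, hypothesis (H$_L$) holds throughout $\mathcal M(\Lambda)$ once $\Lambda$ is small enough.

**Proof of Theorem A.** Rescale so that $r(y_i)=1$. Then (H$_{L_*}$) holds for large $i$, and $H_i\to0$. Proposition 4.5 gives (1), and Proposition 3.2 identifies the limit.

For the last assertion, either $\Lambda r(y)>\varepsilon(n,L_*)$ or $y$ is $L_*$-thin. In the second case, (T1) gives $\operatorname{cut}(y)\le4r(y)$. ∎

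**Proof of Theorem B.** Suppose there are counterexamples $M_i$, with base points $y_i$ and $c\to0$. After a fixed magnification, (H$_{L_*}$) holds. By Proposition 4.5, $r\to0$ uniformly at bounded distance from $y_i$, and bounded balls about $y_i$ have volume tending to zero. This rules out cases 2 and 3.

In case 1, return to the original scale and let $\eta_i=\sup_{B^Y_h(y_i)}r$. Choose $s_i\to0$ with $\eta_i=o(s_i^2)$, and magnify by $1/s_i$. By Proposition 5.1 we obtain a collapsing sequence, for some $L_i\to\infty$. Put $h_i=hs_i$. On bounded sets,
$$H\ge h_i\qquad\text{and}\qquad r=o(h_i),$$
while $\inf_YH\ge-o(h_i)$.

Take $\Pi$ from Lemma 4.1, and choose $x_0$ with $\operatorname{dist}(x_0,\Pi)\ge4$. On $\{|x-x_0|\le2\}$ use Lemma 4.2 with $\kappa=1$ and
$$\varphi_i(x)=\frac{h_i}{4m}\big(1-|x-x_0|^2\big).$$
By (8), $0<w=o(h_i)$ on this set. So $w-\varphi_i$ has a negative minimum, attained where $|x-x_0|<1$. At that point (9) gives
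$$-\tfrac12h_i+h_i\le o(h_i),$$
a contradiction. ∎

## 6. Compactness

**Proof of Theorem C(a).** Theorem B bounds $r$ below on all of $Y_i$, for large $i$. The discussion after (1) gives noncollapsing and convergence, with $S$ disjoint from a fixed collar. The four-dimensional statements follow from (F3), applied at the finitely many points of $S$. ∎

For part (b) we need higher regularity in the collar. It follows from the method of [AKKLT], and we give the argument.

**Lemma 6.1.** *Suppose that $r\ge r_0>0$ on $Y_i=Y$ and that $(\gamma_i,H_i)$ converge smoothly. Suppose that $g_i$ is Einstein, with bounded constant, within a fixed distance of $Y$. Then there is a fixed collar $Y\times[0,t_0)$ of Fermi coordinates on which the $g_i$ are uniformly positive and bounded in every $C^k$.*

*Proof.* The boundary harmonic coordinates of [AKKLT, §2.1] are harmonic extensions of harmonic coordinates of $Y$, together with a harmonic function vanishing on $Y$. In them the Einstein equation has the form $\Delta g_{ab}=F_{ab}(g,\partial g)$. For $a,b\le m$ the boundary conditions are
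$$g_{ab}=\gamma_{ab},\qquad\partial_\nu g^{nn}=-2Hg^{nn},\qquad\partial_\nu g^{an}=-Hg^{an}-\frac{1}{2\sqrt{g^{nn}}}\sum_{c=1}^n g^{ac}\partial_cg^{nn}.$$
These components determine $g$. Applying Schauder estimates to them in the order listed improves a $C^{k,\alpha}$ bound to a $C^{k+1,\alpha}$ bound on a smaller half-ball, for each $k\ge1$.

It therefore suffices to bound below the radius $r'$, defined like $r$ but with the scale-invariant $C^{1,\alpha}$ norm. Suppose that $\min_Yr'\to0$. Rescale so that this minimum is $1$, attained at $y_i$.

Now $r\to\infty$, so the limit is a Euclidean half-space. The convergence has local $C^{1,\alpha}$ bounds: near the boundary because $r'\ge1$, and in the interior by (F2). Solve the Dirichlet problems that define boundary harmonic coordinates on $B^+_{10}$, with the Euclidean coordinates as outer data. The solutions converge to those coordinates in $C^2$ on smaller half-balls.

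In the new coordinates $g_i\to\delta$, with a $C^{2,\alpha}$ bound on $B_5^+$. So $g_i\to\delta$ in $C^{1,\alpha}$ there, and $r'(y_i)\ge2$. This is a contradiction. Uniform smooth charts then give a uniform Fermi collar. ∎

**Proof of Theorem C(b).** The $M_i$ lie in one class $\mathcal M(\Lambda)$. We have $H_i\ge-o(1)$, and case 1 of Theorem B holds with a fixed $h$. Under either hypothesis, $Y$ has bounded diameter in $M_i$. So $r$ is bounded below on $Y$, and Lemma 6.1 applies.

Suppose $Y$ is connected and $\lambda_i\ge0$. We must bound the diameter of $M_i$. Let $\bar H>0$ be the mean of $H$, and choose $f>0$ with $\Delta_\gamma f=\bar H-H$. The inward normal graph of $\varepsilon f$ in the collar has mean curvature
$$H_i+\varepsilon\big(\Delta_{\gamma_i} f+(|A_i|^2+\lambda_i)f\big)+O(\varepsilon^2)\ \ge\ (1-\varepsilon)H+\varepsilon\bar H-C\varepsilon^2-o(1).$$
For a small fixed $\varepsilon$ and large $i$, this is at least $\varepsilon\bar H/2$. Since $\mathrm{Ric}\ge0$, every point enclosed by the graph lies within $2m/(\varepsilon\bar H)$ of it [Ka]. So the diameters are bounded.

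Part (a) now applies. Smooth convergence, with the stated boundary data, follows from Lemma 6.1 and (F2). The $L^2$ bound follows from Lemma 6.1 in the collar, and from (F3) on a bounded number of interior balls. ∎

**Proof of Corollary D.** The metrics are Ricci-flat and $(\gamma_i,H_i)$ converge smoothly, so Theorem C(b) applies. The defining forms are parallel and have a fixed algebraic type. Hence they subconverge smoothly on $X\setminus S$ to parallel forms of the same type. In the Fermi collar, their boundary values converge to the given ones. ∎

**Proof of Corollary E.** Let $X_i$ be the orbifold fillings. We first replace them by smooth manifolds with bounded Ricci curvature.

In normal coordinates on the local cover of an orbifold point, $g=\delta+q+O(|x|^3)$, where $q$ is quadratic and has zero linearized Ricci tensor. Choose a radial function $\chi$, equal to $0$ for $|x|\le\varepsilon^2$ and to $1$ for $|x|\ge\varepsilon$, with
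$$|x||\nabla\chi|+|x|^2|\nabla^2\chi|\le C/|\log\varepsilon|.$$
The metric $\delta+\chi(g-\delta)$ is flat near the point, and its Ricci curvature tends to zero with $\varepsilon$. Replace the vertex of the flat cone by a very small ALE space of Kronheimer [Kr], cut off to the cone. The ALE metric decays to the cone at order four, so the additional Ricci curvature can be made arbitrarily small.

Taking $\varepsilon$ small, depending on $X_i$, we obtain manifolds $M_i$ with $|\mathrm{Ric}|\le1$. They have the same boundary data as $X_i$, and $d_{GH}(M_i,X_i)\to0$. Each modified region lies in an interior ball of radius $o(1)$ whose volume is at most $0.6$ times the Euclidean value.

Theorem B bounds $r$ below on $Y$. A boundary chart contains no such ball, so a fixed collar of $M_i$ is unmodified, and Lemma 6.1 applies. The diameter argument above applies to the Ricci-flat orbifolds $X_i$, since a minimizing geodesic cannot pass through an isolated orbifold point.

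By Theorem C(a), the $M_i$ subconverge to an orbifold $X$. By the volume ratio and (F2), the modified regions can accumulate only on $S$. So the hyperkähler structures of $X_i$ converge smoothly on $X\setminus S$, up to the boundary. By (F3) the limit metric extends smoothly over the orbifold points, and so does the parallel triple. Its boundary value is the limiting framing. ∎
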